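\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{\bf Clifford theory for finite Hopf algebroids:\\
length, radicals and invariants}
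\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Clifford's theorem for Galois extensions $N\subset M$ over an arbitrary
finite dimensional Hopf algebra $H$, with no condition on the algebra $N$:
restriction and induction take simple modules to modules of length at most
$\dim H$. This is a case of a theorem on the monoidal categories attached to
finite Hopf algebroids and to finite tensor categories. We give a necessary and
sufficient condition for Clifford's theorem to hold in all their actions on
abelian categories. It follows that restriction preserves chain conditions and
Krull dimension, that crossed products with semisimple Hopf algebras preserve
semiprimitivity, and that a finite dimensional Hopf algebra acting on a
non-zero, possibly non-unital, domain has non-zero invariants.
\end{abstract}

\section{Introduction}

A finite quantum groupoid should do for a ring extension $N\subset M$ what the
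quotient group does for a normal subgroup of finite index. B\"ohm and
Szlach\'anyi \cite{BSz}, building on \cite{KSz}, identified this symmetry for
depth 2 Frobenius extensions: it is a Hopf algebroid with a non-degenerate
integral. In representation theory the first thing one wants from such a
symmetry is Clifford's theorem \cite{Cl}. A simple $M$-module should have finite
length over $N$, its constituents should form one orbit, and the simple
$M$-modules over an orbit should be classified by a stabilizer.

For group graded rings this is the theory of Dade \cite{Da}. For finite
normalizing extensions finite length and the descent of the noetherian property
are due to Formanek and Jategaonkar \cite{FJ}. In both cases one can move
submodules by the elements of a finite set. A Hopf algebra need not provide such
elements. Schneider \cite{Sch} developed a Clifford correspondence for Hopf
Galois extensions under stability assumptions. For a general finite dimensional
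Hopf algebra, however, the results known to us put some finiteness condition on
the ring or on the module. The theorem of Bergen, Cohen and Fischman on
irreducible actions \cite{BCF} assumes finite Goldie rank. The projectivity
theorems of Skryabin and Van Oystaeyen \cite{Sk,SvO} concern semilocal or
artinian algebras. Their counterpart for finite tensor categories, conjectured
by Etingof and Ostrik and proved by Coulembier, Stroi\'nski and Zorman
\cite{CSZ}, concerns algebras of finite length.

Finite length is not a formal consequence of duality. Stafford \cite{St} found a
simple module over a semisimple Lie algebra whose tensor product with a finite
dimensional module has infinite length. See \cite{MMM} for positive results in
that setting.

In this paper we determine when Clifford's theorem holds. The Hopf algebroid of
\cite{BSz}, if finite dimensional, gives a rigid monoidal category with finitely
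many indecomposable objects, generated by the bimodule $P={}_NM_N$. Theorem
\ref{main} states that $P$ takes simple objects to objects of finite length, in
every action on an abelian category, if and only if the multiplication table of
the summands of $P$ has a property which we call recurrence. In that case every
simple object generates an exact module category. Recurrence holds whenever the
trivial module is semisimple. It therefore holds for all finite tensor
categories and all finite dimensional Hopf and weak Hopf algebras, in any
characteristic.

For a faithfully flat Galois extension $N\subset M$ over a finite dimensional
Hopf algebra $H$ the outcome is the following. Simple $M$-modules have length at
most $\dim H$ over $N$, and they are semisimple over $N$ if $H$ is cosemisimple.
The same bound holds for the modules induced from simple $N$-modules, and these
are semisimple if $H$ is semisimple. The simple $M$-modules containing a given
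simple $N$-module correspond to the simple modules of a quasi-Frobenius ring.
An $M$-module is noetherian, or artinian, if and only if it is so over $N$.

We apply this to two problems on Hopf algebra actions, a subject surveyed in
\cite{Mo,Sk2}. The first is the semiprimitivity problem, together with the
stability of the Jacobson radical. Linchenko, Montgomery and Small \cite{LMS}
solved it for affine or algebraic PI-algebras in characteristic zero; see
\cite{Ch} for recent work on finite dimensional algebras. We solve it for all
algebras over all fields. The second is the existence of invariants. Kharchenko
\cite{Kh} proved that a finite group acting on a non-zero ring without nilpotent
elements has a non-zero fixed point, whatever the characteristic. This was
extended to restricted Lie algebras in \cite{BG}, and to Hopf algebras with
cocommutative coradical in \cite{BT}. For rings without zero divisors we prove
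it for every finite dimensional Hopf algebra.

The proof of the main theorem has two steps. The first, Lemma \ref{count}, is a
counting argument which produces a finiteness condition where none was assumed.
It is the main new idea. The second, Lemma \ref{split}, is a projectivity
theorem over an artinian ring. Its statement, and the use of Perron--Frobenius
theory against a nilpotent stable ideal, are modelled on \cite{Sk,KMMZ,CSZ}. We
give a complete proof, since our endomorphism rings need not be finite
dimensional.

Section \ref{prel} fixes the categorical setting and Section \ref{examples}
connects it with Hopf algebroids and Hopf Galois extensions. Section
\ref{clifford} contains the main theorem and its consequence for chain
conditions. The applications to rings are in Section \ref{rings}.

\section{Preliminaries on finite symmetries}\label{prel}

Algebras, categories and functors are linear over a field $k$, and $k$ acts
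centrally on bimodules. All categories are small in a suitable universe. We
write $nV$ for the direct sum of $n$ copies of $V$, $\add V$ for the full
subcategory of direct summands of the objects $nV$, and $|V|$ for the length of
$V$. Tensor products in a monoidal category, and its actions, are often denoted
by juxtaposition. In particular $P^n$ is a tensor power.

\begin{defi}\label{sym}
A \emph{finite symmetry} is a monoidal category $\cC=\add(\one\oplus P)$, with
finite dimensional Hom spaces and split idempotents, together with an object
$P\ne0$ and a morphism $\psi\colon P\to\one$ such that
\begin{itemize}
\item[i)] $P^2\in\add P$, and $P$ has a left and a right dual, both in $\add P$;
\item[ii)] $\psi P$ and $P\psi$ are split epimorphisms $P^2\to P$.
\end{itemize}
An \emph{action} of $(\cC,P)$ on an abelian category $\cV$ is a strong monoidal
functor from $\cC$ to the endofunctors of $\cV$ such that
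$\psi V\colon PV\to V$ is epic for all $V\in\cV$.
\end{defi}

Let $P_1,\dots,P_r$ represent the indecomposable summands of $P$. For
$X\in\cC$ let $X^\vee$ and ${}^\vee\!X$ be the duals which act as the left and
the right adjoint of $X$, respectively. Duality permutes the $P_i$. Together
with ii) this gives
\[ \add P^\vee=\add{}^\vee\!P=\add P^n=\add P\qquad(n\ge1). \]
In an action every $X\in\cC$ is an exact functor and $P$ is faithful. Moreover
\begin{equation}\label{adj}
\Hom(PV,V')\ne0\quad\Longleftrightarrow\quad\Hom(V,PV')\neq0 .
\end{equation}
The action descends to the quotient by any Serre subcategory stable under $P$.

The category $\cC^{\rm op}$, with the object $P^\vee$ and the morphism
$\psi^\vee$, is again a finite symmetry. It acts on $\cV^{\rm op}$. Indeed,
$\psi^\vee V$ is monic because $P\psi^\vee V$ is split monic and $P$ is exact
and faithful.

The relation $P_j\in\add PP_i$ is reflexive and transitive. It is the left
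preorder of Mazorchuk and Miemietz \cite{MM}. Let $K$ be the real algebra with
basis $[P_1],\dots,[P_r]$ and multiplication given by the tensor product. An
element of $K$ is \emph{positive} if all its $r$ coefficients are $>0$.

\begin{defi}
A finite symmetry is \emph{recurrent} if $P_j\in\add PP_i$ implies
$P_i\in\add PP_j$. A \emph{weight} is a positive idempotent of $K$.
\end{defi}

By duality, recurrence is equivalent to the symmetry of the relation
$P_j\in\add P_iP$.

\begin{lemma}\label{ssunit}
If the right $\End P$-module $\Hom(P,\one)$ is semisimple then $(\cC,P)$ is
recurrent.
\end{lemma}

\begin{proof}
Let $P_j\in\add PP_i$. The morphisms $P\to\one$ which factor through
$\add PP_j$ form a submodule $U'$. Choose a complement $U''$ and write
$\psi=\psi'+\psi''$ accordingly. Consider
${\rm ev}\ot\psi''\colon P_j^\vee P_jP\to\one$. It factors both through
${\rm ev}$ and through $\psi''$, so its composite with any morphism from $P$
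lies in $U'\cap U''=0$. Hence it is zero, and by adjunction $P_j\psi''=0$.

Since $P_i\psi$ is split epic and $\End P_i$ is local, one of $P_i\psi'$ and
$P_i\psi''$ is split epic. In the second case $X\psi''$ would be split epic for
all $X\in\add PP_i$, which fails for $X=P_j$. So $P_i\psi'$ is split epic and
$P_i\in\add P_iPP_j\subset\add PP_j$.
\end{proof}

\begin{lemma}\label{weight}
If $(\cC,P)$ is recurrent then there is a positive $g\in K$ with $g[P]g=g$. In
particular $g[P]$ is a weight.
\end{lemma}

\begin{proof}
The left and right preorders are equivalence relations. Consider the classes of
the equivalence relation they generate. If $P_iP_j\neq0$ then $P_i$, $P_j$ and
the summands of $P_iP_j$ are in the same class. So $K$ is the product of the
spans of the classes, and we may treat one class at a time.

Left multiplication by $[P]$ is block diagonal, and all entries of each block
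are positive. The Perron eigenvalue $\lambda_i$ of the block containing $P_i$ is
the growth rate of the number of summands of $P^nP_i$. If $P_j\in\add P_iP$ then
$\lambda_j\le\lambda_i$. Hence the $\lambda_i$ have a common value $\lambda$. By
Perron's theorem $g=\lim_n\lambda^{-n-1}[P]^n$ exists and is positive. Finally
$g[P]g=\lim_n\lambda^{-2n-2}[P]^{2n+1}=g$.
\end{proof}

\section{The motivating examples}\label{examples}

\subsection{The Hopf algebroid of a depth 2 Frobenius extension}

Let $N\subset M$ be a Frobenius extension of algebras. Thus there are an
$N$-bimodule map $\psi\colon M\to N$ and elements $u_i,v_i\in M$ with
$\sum\psi(mu_i)v_i=m=\sum u_i\psi(v_im)$ for all $m$. The extension has
\emph{depth 2}, with constant $d$, if
\begin{equation}\label{D2}
M\ot_NM\ \text{ is a direct summand of $dM$, as an $N$-$M$ and as an $M$-$N$
bimodule.}
\end{equation}
Then $A=\End{}_NM_N$ is a Hopf algebroid over the centralizer $R$ of $N$ in $M$
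\cite[Section 3]{BSz}. The functor $\Hom_{N\text-N}(M,-)$ identifies $\add M$
with the finitely generated projective right $A$-modules. It takes $N$ to the
trivial module $\Hom_{N\text-N}(M,N)=\{\psi(c\,-)\mid c\in R\}\cong R$.

\begin{prop}\label{algebroid}
Let $N\subset M$ be a depth 2 Frobenius extension with $\psi$ surjective and
$\dim R<\infty$.
\begin{itemize}
\item[i)] The $N$-bimodule $P=M$ and the $M$-bimodule $P'=M\ot_NM$ generate
finite symmetries. They act on the left $N$-modules and on the left $M$-modules,
respectively.
\item[ii)] The first symmetry is recurrent if the trivial $A$-module is
semisimple. This is so if $A$ is semisimple or if $R$ is simple.
\item[iii)] If the first symmetry is recurrent then the second has a weight.
\end{itemize}
\end{prop}

\begin{proof}
i) The space $A\cong\Hom_{M\text-N}(M\ot_NM,M)$ is a summand of $dR$ by
(\ref{D2}). So $\add(N\oplus M)$ has finite dimensional Hom spaces. The same
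holds for $\add(M\oplus P')$, because
\[ \Hom_{M\text-M}(M,Y)\subset\Hom_{M\text-M}(P',Y)=\Hom_{N\text-N}(N,Y). \]
Both $P$ and $P'$ are self-dual by the Frobenius property. By (\ref{D2}),
$P^2\in\add P$ and $P'^2\in\add P'$. The map $m\mapsto\sum mu_i\ot v_i$ is a
section of $\psi P$ and of $P\psi$. For $P'$ the role of $\psi$ is played by the
multiplication, and the section is $m\ot m'\mapsto m\ot1\ot m'$.

ii) Apply Lemma \ref{ssunit}. The algebra $A$ contains the left and right
multiplications by $R$, and $\psi(mc)=\psi(\nu(c)m)$ for the Nakayama
automorphism $\nu$ of $R$. So every $A$-submodule of $R$ is a two-sided ideal.

iii) Take $g=\sum g_i[P_i]$ from Lemma \ref{weight}. Then
$\sum g_i[M\ot_NP_i\ot_NM]$ is idempotent. It is positive because $P'$ is a
summand of $M\ot_NP\ot_NM=P'^2$.
\end{proof}

\subsection{Tensor categories and Hopf Galois extensions}

\begin{ex}\label{tensor}
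\emph{Finite multitensor categories.} Let $\mathcal D$ be a finite abelian rigid
monoidal category with semisimple unit, for instance the category of finite
dimensional modules over a finite dimensional weak Hopf algebra. Let $P$ be a
projective generator with an epimorphism $\psi\colon P\to\one$. Tensor products
and duals of projective objects are projective \cite{EO}, so $P$ generates a
finite symmetry. It is recurrent by Lemma \ref{ssunit}. It acts on every abelian
$\mathcal D$-module category in which $X\mapsto XV$ is right exact.
\end{ex}

\begin{ex}\label{galois}
\emph{Hopf Galois extensions.} Let $H$ be a Hopf algebra of dimension $d$ and
$M$ a right $H$-comodule algebra with coinvariants $N$. Suppose that $M_N$ is
faithfully flat and that one, hence both, of the maps $M\ot_NM\to M\ot H$,
\[ \beta(m\ot m')=mm'_{(0)}\ot m'_{(1)},\qquad
   \beta'(m\ot m')=m_{(0)}m'\ot m_{(1)} \]
are bijective. Smash products $N\#H$ and crossed products with invertible
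cocycle are of this kind \cite{Mo}. The extension is Frobenius \cite{KT}, and
$\beta,\beta'$ give (\ref{D2}).

For a finite dimensional left $H$-comodule $X$ consider the $N$-bimodule
$M\,\square_HX$, as in \cite{Ul}. Flatness and $\beta$ give
$M\ot_N(M\,\square_HX)\cong M\ot X$. By faithful flatness it follows that
$M\,\square_H-$ is exact, and that multiplication
\[ (M\,\square_HX)\ot_N(M\,\square_HY)\to M\,\square_H(X\ot Y) \]
is bijective. This strong monoidal functor takes the projective generator $P=H$
to ${}_NM_N$.

The finite dimensional left $H$-modules, with the reversed tensor product, act
on left $M$-modules by $W\mapsto W\ot X$, where
$m(w\ot x)=m_{(0)}w\ot m_{(1)}x$. By $\beta'$ the projective generator $P'=H$
acts as $M\ot_N-$. Both symmetries are recurrent by Example \ref{tensor}.

If $H$ is cosemisimple then $\one$ is a summand of $P$. So the extension is
\emph{split}: $N$ is a summand of ${}_NM_N$. If $H$ is semisimple then the
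counit $P'\to\one$ splits. So the extension is \emph{separable}: the
multiplication $M\ot_NM\to M$ has a bimodule section.
\end{ex}

\section{Clifford's theorem}\label{clifford}

\subsection{The statement}

Given an action on $\cV$ and a simple object $L$, let $\cV_L$ be the full
subcategory of subquotients of the objects $nPL$. It contains $L$ and is stable
under $P$.

\begin{theorem}\label{main}
For a finite symmetry $(\cC,P)$ the following are equivalent.
\begin{itemize}
\item[i)] It is recurrent.
\item[ii)] It has a weight.
\item[iii)] In every action on an abelian category, $PL$ has finite length for
every simple object $L$.
\end{itemize}
If they hold then for every action and every simple object $L$:
\begin{itemize}
\item[a)] $P$ takes short exact sequences in $\cV_L$ to split ones.
\item[b)] $PL$ is a projective generator and an injective cogenerator of
$\cV_L$, and $\cV_{L'}=\cV_L$ for every simple $L'\in\cV_L$.
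\item[c)] If $P^2$ is a summand of $dP$ then $|PL|\le d^2$.
\end{itemize}
\end{theorem}

The simple objects of $\cV_L$ form the \emph{orbit} of $L$. By b) the orbits are
finite and partition the simple objects. Each member of the orbit of $L$ is both
a subobject and a quotient of $PL$. In Example \ref{tensor}, a) says that
$\cV_L$ has the exactness property of \cite{EO}.

\subsection{Counting simple quotients}

Fix an action on $\cV$ and one representative of each isomorphism class of
simple objects. For $L$ simple let $\Sigma(L)$ be the set of simple quotients of
$PL$, and put
\[ \tau(L)=\sum_{L'\in\Sigma(L)}\dim_{\End L'}\Hom(PL,L'). \]
We have $L\in\Sigma(L)$. If $L'\in\Sigma(L)$ then $PL'$ is a quotient of
$P^2L\in\add PL$. Hence $\Sigma(L')\subset\Sigma(L)$, and $\tau(L')$ is finite
if $\tau(L)$ is. The next lemma does not use recurrence.

\begin{lemma}\label{count}
For every simple $L$ there is $L'\in\Sigma(L)$ with $\tau(L')<\infty$.
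\end{lemma}

\begin{proof}
Suppose not. We construct $L_0=L$, $L_1,L_2,\ldots\in\Sigma(L)$ and epimorphisms
$f_m\colon PL_{m-1}\to L_m$. Put $F_0={\rm id}_L$ and, for $m\geq1$,
\[ F_m=f_m\circ PF_{m-1}\colon P^mL\to L_m,\qquad
   W_m=\{F_m\circ pL\mid p\in\cC(P,P^m)\}\subset\Hom(PL,L_m). \]
Each $F_m$ is epic and each $W_m$ is finite dimensional over $k$. We require
that for every simple $L'$
\begin{equation}\label{direct}
\text{the sum }\sum_{m\geq1,\ L_m=L'}(\End L')\,W_m\ \subset\ \Hom(PL,L')
\ \text{ is direct.}
\end{equation}

Let $f_1,\dots,f_{m-1}$ be chosen. If $PL_{m-1}$ has a simple quotient other
than $L_1,\dots,L_{m-1}$, let $f_m$ be an epimorphism onto it. Otherwise, since
$\tau(L_{m-1})=\infty$, there is a simple $L'$ for which $\Hom(PL_{m-1},L')$ is
infinite dimensional over $D=\End L'$. Choose a $D$-linear projection $\pi$ of
$\Hom(PL,L')$ onto the sum of the spaces $DW_j$ with $j<m$ and $L_j=L'$. This
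sum is finite dimensional over $D$. So the equations
\[ \pi(f\circ PF_{m-1}\circ pL)=0,\qquad p\in\cC(P,P^m), \]
amount to finitely many $D$-linear conditions on $f\in\Hom(PL_{m-1},L')$. Take
$L_m=L'$ and let $f_m$ be a non-zero solution. Then $DW_m\subset\ker\pi$, and
(\ref{direct}) is preserved.

Now fix $n\geq2$. The space
\[ Z=\{F_n\circ qL\mid q\in\cC(P^2,P^n)\}\subset\Hom(P^2L,L_n) \]
is a finite dimensional right module over $B=\End P^2$. It is non-zero because
$F_n\ne0$ and $P^n\in\add P^2$. For $0<m<n$ let $Z_m\subset Z$ be spanned by the
elements with $q=p'\ot p$, where $p'\in\cC(P,P^{n-m})$ and $p\in\cC(P,P^m)$. The
identities of $P^{n-m}$ and of $P^m$ are sums of morphisms factoring through
$P$. Hence $Z=Z_mB$, and
\begin{equation}\label{large}
\dim Z_m\ge\dim Z/\dim B .
\end{equation}

We claim that the sum of the $Z_m$ is direct. We can write
$F_n=G_m\circ P^{n-m}F_m$ with $G_m\colon P^{n-m}L_m\to L_n$. Then
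\begin{equation}\label{factor}
F_n\circ(p'\ot p)L=(G_m\circ p'L_m)\circ P(F_m\circ pL).
\end{equation}
For $0<m<n$ choose a basis $(w_{m,s})_s$ of $(\End L_m)W_m$ over $\End L_m$.
Together these define a morphism $w\colon PL\to\bigoplus_{m,s}L_m$. By
(\ref{direct}), no non-zero morphism from this semisimple object to a simple
object vanishes on the image of $w$. So $w$ is epic, and so is $Pw$. Therefore
composition with $Pw$ is an injection
\[ \bigoplus_{m,s}\Hom(PL_m,L_n)\longrightarrow\Hom(P^2L,L_n). \]
By (\ref{factor}), $Z_m$ lies in the image of the summands with first index $m$.
This proves the claim.

Now (\ref{large}) gives $n-1\le\dim B$. This is a contradiction, since $n$ is
arbitrary.
\end{proof}

\subsection{A splitting lemma}

A morphism $f$ is \emph{regular} if $fgf=f$ for some $g$. Equivalently, its
kernel and its image are direct summands. Finite direct sums and retracts of
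regular morphisms are regular.

\begin{lemma}\label{split}
Suppose that $(\cC,P)$ has a weight. Let $\Sigma$ be a non-empty finite set of
simple objects such that $\Sigma(L)=\Sigma$ and $\tau(L)<\infty$ for all
$L\in\Sigma$. Put $S=\bigoplus_{L\in\Sigma}L$ and $\cP=\add PS$. Then
$E=\End PS$ is left artinian, and $Pf$ is regular for every morphism $f$ of
$\cP$.
\end{lemma}

\begin{proof}
As a left $\End S$-module, $E\cong\Hom(P^\vee PS,S)$ has finite length. So $E$
is left artinian. In this proof a module is a finitely generated left
$E$-module, regarded as an additive covariant functor $F$ on $\cP$.

For $X\in\add P$ put $(F\cdot X)(Y)=F(XY)$. This is exact in $F$, additive in
$X$, and satisfies $(F\cdot X)\cdot X'=F\cdot XX'$. Since
\begin{equation}\label{repr}
\Hom(Y,-)\cdot X=\Hom(X^\vee Y,-),
\end{equation}
it preserves finite generation and projectivity. Since $\psi Y$ is split epic
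for $Y\in\cP$, every module $F$ is a quotient of $F\cdot P$.

Let $\sum h_i[P_i]$ be a weight, and write $\tp F=F/\rad F$. Define
\[ t(F)=\sum_ih_i\,|\tp(F\cdot P_i)| . \]
Idempotency of the weight gives $\sum_jh_j\,t(F\cdot P_j)=t(F)$. For
$F'\subset F$ we have $t(F)\le t(F')+t(F/F')$, because $\tp$ is right exact.
Equality holds only if $\tp(F'\cdot P)\to\tp(F\cdot P)$ is injective.

Let $s(F)$ be the sum of the values of $t$ on the composition factors of $F$,
and let $\delta=s-t$. Then $\delta\ge0$ and
$\delta(F)\ge\delta(F')+\delta(F/F')$. So the modules with $\delta=0$ are closed
under subquotients and finite direct sums. We show that $\delta=0$ identically.

\smallskip\noindent\emph{Step 1: $\delta(F\cdot P)=0$ for simple $F$.}
The function
\[ u(F)=\sum_jh_j\,s(F\cdot P_j)-s(F) \]
is additive on short exact sequences. For simple $F$ we have $s(F)=t(F)$, so
$u(F)=\sum_jh_j\,\delta(F\cdot P_j)$. Hence $u\ge0$ on all modules. Idempotency
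gives $\sum_ih_i\,u(F\cdot P_i)=0$, so $u(F\cdot P)=0$. As $F$ is a quotient of
$F\cdot P$, also $u(F)=0$. For simple $F$ this is the assertion.

\smallskip\noindent\emph{Step 2: the module $T=(E/\rad E)\cdot P$ is faithful.}
The morphisms of $\cP$ killed by the functor $E/\rad E$ form a nilpotent ideal
$\rad\cP$. Suppose that $0\ne f\in E$ kills $T$. Then $Pf\in\rad\cP$, and hence
$Xf\in\rad\cP$ for all $X\in\add P$.

The adjoint $P^\vee PS\to S$ of $f$ is non-zero and factors through $P^\vee f$.
One of its components is an epimorphism $e\colon P^\vee PL\to L'$ with
$L,L'\in\Sigma$. Compose $Pe$ with an epimorphism $PL'\to L$. We obtain an
epimorphism $g\colon XL\to L$, where $X=PP^\vee P$, which factors through
$PP^\vee f$. For $Y\in\add P$ the morphism $Yg$ belongs to $\cP$ and factors
through $YPP^\vee f$. So it is in $\rad\cP$. But
\[ Pg\circ PXg\circ\dots\circ PX^{n-1}g\colon\ PX^nL\to PL \]
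is epic, hence non-zero, for every $n$. This contradicts nilpotency.

\smallskip\noindent\emph{Step 3: conclusion.}
A left artinian ring embeds in a finite direct sum of copies of any faithful
module. So Steps 1 and 2 give $\delta(E)=0$. Therefore $\delta=0$ identically,
and $t$ is additive.

Let $F'\subset F$ with $F$ projective, and let $Q\to F'\cdot P$ be a projective
cover. The composite $Q\to F\cdot P$ is a map of projective modules which is
injective on tops. Such a map is split monic. Hence $F'\cdot P$ is a summand of
$F\cdot P$, and $(F/F')\cdot P$ is projective.

Thus $-\cdot P$ takes all modules to projective ones. It therefore splits all
short exact sequences, and takes all module maps to regular ones. Apply this to
$\Hom(f,-)$, where $f$ is a morphism of $\cP$. By (\ref{repr}) and Yoneda's
lemma $P^\vee f$ is regular. Since $P\in\add P^\vee$, so is $Pf$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

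The implication i)$\Rightarrow$ii) is Lemma \ref{weight}.

\smallskip\noindent ii)$\Rightarrow$iii), a), b), c).
The action extends to the ind-completion of $\cV$, which is a Grothendieck
category. There every subobject of an object of $\cV$ is a directed union of
subobjects from $\cV$. So $L$ remains simple. Also, if $PL$ has finite length in
the completion then $\cV_L$ is the same in both categories. We may therefore
assume that $\cV$ is a Grothendieck category.

For every simple $L'$ the object $PL'$ is then finitely generated. Indeed, let
$PL'$ be a directed union of subobjects $V_\alpha$. The functor ${}^\vee\!P$ is
exact and preserves colimits, so the unit $L'\to{}^\vee\!PPL'$ factors through
some ${}^\vee\!PV_\alpha$. By adjunction $V_\alpha=PL'$. By Zorn's lemma, every
non-zero quotient of a finite sum of such objects $PL'$ has a simple quotient.

By Lemma \ref{count} some $L'\in\Sigma(L)$ has $\tau(L')<\infty$. Among these
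choose one for which the finite set $\Sigma=\Sigma(L')$ is minimal. Then
$\Sigma$ satisfies the hypotheses of Lemma \ref{split}. With $\cP$ as in that
lemma, put
\[ \cB=\{V\in\cV\mid PV\in\cP\}. \]
This full additive subcategory contains $\Sigma$ and $\cP$. If $f$ is a morphism
of $\cB$ then $Pf$ is in $\cP$, so $P^2f$ is regular. As $P\in\add P^2$, the
morphism $Pf$ is regular too. Hence $\cB$ is closed under kernels and cokernels,
and $P$ splits the short exact sequences of $\cB$.

A non-zero $V\in\cB$ is a quotient of $PV\in\cP$. So it has a maximal subobject
$V'$. For any such $V'$ the quotient $V/V'$ is in $\Sigma$, hence $V'\in\cB$ and
$PV\cong PV'\oplus P(V/V')$. The category $\cP$ is Krull--Schmidt, since $E$ is
left artinian. Induction on the number of indecomposable summands of $PV$ now
shows that $V$ has finite length, with composition factors in $\Sigma$, and that
all its subobjects are in $\cB$. Thus $\cB$ is closed under subquotients.

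We return to $L$. Since $L'$ is a quotient of $PL$, (\ref{adj}) gives an
embedding $L\subset PL'\in\cB$. Hence $L\in\Sigma$ and $PL\in\cB$. This proves
iii).

Every member of $\Sigma$ is a quotient of $PL$. So every object of $\cP$, and
hence of $\cB$, is a quotient of some $nPL$. Therefore $\cB=\cV_L$, and the same
holds for every other member of $\Sigma$. This gives a). By a) the functors
\[ \Hom(PL,-)=\Hom(L,{}^\vee\!P-),\qquad \Hom(-,PL)=\Hom(P^\vee-,L) \]
are exact on $\cV_L$. Every member of $\Sigma$ embeds in $PL$ by (\ref{adj}).
This proves b).

For c), let $m\geq1$ be the multiplicity of $L$ in $PL$. The multiplicity of $L$
in $P^2L$ is at most $dm$. It is at least $m^2$, so $m\le d$. By b) it is also
at least $|PL|$. Hence $|PL|\le d^2$.

\smallskip\noindent iii)$\Rightarrow$i).
Let $\cV$ be the category of contravariant functors from $\add P$ to finite
dimensional vector spaces. The formula $(XF)(Y)=F(X^\vee Y)$ defines an action,
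since $\psi^\vee Y$ is split monic for $Y\in\add P$. Let $L_i$ be the simple
functor with $L_i(P_i)\ne0$. Then $L_j$ is a composition factor of $PL_i$ if and
only if $P_i\in\add PP_j$.

Suppose that i) fails. Then there are $i,j$ such that $L_j$ occurs in $PL_i$
while $L_i$ does not occur in $PL_j$. The Serre subcategory $\cS$ generated by
$PL_j$ is stable under $P$. It contains $L_j$ but not $L_i$.

Let $\cV^\infty$ be the category of sequences $(V_n)_{n\ge0}$ in $\cV$ equipped
with isomorphisms $V_n\cong V_{n+1}$ in $\cV/\cS$. Its morphisms are the
sequences of morphisms compatible with these isomorphisms. It is abelian, with
termwise kernels and cokernels, and $(\cC,P)$ acts on it termwise. The constant
sequence $L=(L_i,L_i,\dots)$ is simple, because $L_i$ is non-zero in $\cV/\cS$.

Choose $Z'\subset Z\subset PL_i$ with $Z/Z'\cong L_j$. The sequences with $n$
initial terms $Z$ and all other terms $Z'$ are subobjects of $PL$. They form an
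infinite strictly ascending chain, so iii) fails. \qed

\subsection{Chain conditions}

Since Theorem \ref{main} holds in any abelian category, it can be applied in
quotient categories. The use of a complement in the next proof follows the
argument for normalizing extensions in \cite{FJ}.

\begin{theorem}\label{chain}
Let a recurrent finite symmetry act on $\cV$, and let $V\in\cV$. Then $PV$ is
noetherian (artinian) if and only if $V$ is. If one of $V$ and $PV$ has Krull
dimension then so does the other, and the dimensions agree.
\end{theorem}

\begin{proof}
Let $\cS$ be the Serre subcategory of objects $V$ with $PV$ noetherian. It is
stable under $P$. Its objects are noetherian, since $V$ is a quotient of $PV$.

Suppose that some noetherian $V$ is not in $\cS$. Passing to a quotient, we may
assume that all proper quotients of $V$ are in $\cS$. Then $V$ is simple in
$\cV/\cS$ and has no non-zero subobject in $\cS$. By adjunction $P^2V$ has no
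such subobject either.

Let $Z_1\subset Z_2\subset\cdots$ be subobjects of $PV$. Apply Theorem
\ref{main} in $\cV/\cS$. After dropping finitely many terms we have
$Z_n/Z_1\in\cS$ for all $n$. By a) there is a subobject $Z'\subset P^2V$ which
is a complement of $PZ_1$ in $\cV/\cS$. Each $Z'\cap PZ_n$ lies in $\cS$, so it
is zero. The quotient $P^2V/(Z'\oplus PZ_1)$ lies in $\cS$, so it is noetherian.
Hence the chain $Z'\oplus PZ_n$ stops. Since $P$ is exact and faithful, so does
the chain $Z_n$. Thus $V\in\cS$, a contradiction.

The artinian case is the noetherian case in $\cV^{\rm op}$.

Let $\cS_\alpha$ be the Serre subcategory of objects of Krull dimension
$<\alpha$. An object has Krull dimension $\le\alpha$ if and only if it is
artinian in $\cV/\cS_\alpha$. By induction on $\alpha$ we may assume that
$\cS_\alpha$ is stable under $P$. The artinian case in $\cV/\cS_\alpha$ then
shows that $V$ has dimension $\le\alpha$ if and only if $PV$ does.
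\end{proof}

\section{Modules, radicals and invariants}\label{rings}

\subsection{The Clifford correspondence}

For an extension $N\subset M$ let $\Ind=M\ot_N-$ and $\Res$ denote induction and
restriction of left modules.

\begin{defi}
A depth 2 Frobenius extension $N\subset M$ is \emph{recurrent} if $\Res\Ind$ and
$\Ind\Res$ are the functors $P$ and $P'$ in actions of two recurrent finite
symmetries.
\end{defi}

The Hopf Galois extensions of Example \ref{galois} are recurrent, with
$d=\dim H$. By Theorem \ref{main}, so are the extensions of Proposition
\ref{algebroid} whose first symmetry is recurrent. In particular this covers
Hopf algebroids with semisimple trivial module.

\begin{theorem}\label{ext}
Let $N\subset M$ be a recurrent extension with constant $d$. Let $W$ be a simple
$M$-module and $L$ a simple $N$-module.
\begin{itemize}
\item[i)] $\Res W$ and $\Ind L$ have length at most $d$.
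\item[ii)] The composition factors of $\Res W$ form a full orbit. Each of them
is a submodule and a quotient of $\Res W$.
\item[iii)] The ring $E_L=\End_M(\Ind L)$ is quasi-Frobenius. The functor
$\Hom_N(L,-)$ gives a bijection, up to isomorphism, between the simple
$M$-modules containing $L$ and the simple right $E_L$-modules.
\item[iv)] If the extension is split then $\Res W$ is semisimple. If it is
separable then $\Ind L$ is semisimple.
\item[v)] On arbitrary modules, $\Ind$ and $\Res$ preserve and reflect the
noetherian property, the artinian property and Krull dimension.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\cV$ be the category of left $N$-modules. The Frobenius property gives
$\Ind\cong\Hom_N(M,-)$. Since $\Res W$ is finitely generated, it has a simple
quotient $L_0$. Then $W$ embeds in $\Ind L_0$, so $\Res W\in\cV_{L_0}$.

Let $L'$ be a simple submodule of $\Res W$. Any member of the orbit of $L_0$
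embeds in $PL'\subset P\Res W$. It is also a quotient of $PL_0$, hence of
$P\Res W$. By (\ref{D2}), $P\Res W$ is a summand of $d\Res W$. This proves ii).

Let $\cW_L$ be the category of $M$-modules whose restriction lies in $\cV_L$.
Its objects have finite length, and it contains $\Ind L$. By ii) its simple
objects are the simple $M$-modules containing $L$. These are the simple
quotients of $\Ind L$.

For i), each composition factor $L'$ of $\Res W$ has $W$ as a quotient of
$\Ind L'$. Each composition factor of $\Ind L$ contains $L$. With (\ref{D2})
this gives
\[ |\Res W|^2\le|\Res\Ind\Res W|\le d\,|\Res W|,\qquad
   |\Ind L|^2\le|\Ind\Res\Ind L|\le d\,|\Ind L| . \]

The functor $\Res$ is a retract of $P\Res$. So by Theorem \ref{main}\,a) every
short exact sequence in $\cW_L$ splits over $N$. By the two adjunctions,
$\Ind L$ is projective and injective in $\cW_L$. It is a generator, since it
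maps onto every simple object. Hence $\Hom_M(\Ind L,-)=\Hom_N(L,-)$ is an
equivalence of $\cW_L$ with the finitely generated right $E_L$-modules, and
$E_L$ is right artinian and right self-injective. This proves iii).

If the extension is split then the identity functor is a retract of $P$, so
$\cV_L$ is semisimple. If it is separable then sequences of $M$-modules which
split over $N$ split over $M$, so $\cW_L$ is semisimple. This proves iv).

Both $\Ind$ and $\Res$ are exact and faithful, so they embed lattices of
submodules. Therefore v) follows from Theorem \ref{chain} for $P$ and $P'$.
\end{proof}

Applying i) and v) to the $N\#H$-module $N$ we obtain the following. Its last
statement removes the Goldie rank hypothesis in \cite{BCF} for finite
dimensional $H$.

\begin{cor}
Let $N$ be a module algebra over a finite dimensional Hopf algebra $H$. If $N$
satisfies the ascending (descending) chain condition on $H$-stable left ideals
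then $N$ is left noetherian (artinian). If $0$ and $N$ are the only $H$-stable
left ideals then $N$ is left artinian of length at most $\dim H$.
\end{cor}

\subsection{The Jacobson radical}

\begin{theorem}\label{radical}
Let $N\subset M$ be a recurrent extension with constant $d$, and let
$I=N\cap\rad M$. Then
\[ (\rad N)^d\subset I\subset\rad N,\qquad(\rad M)^d\subset MI\subset\rad M. \]
If the extension is split then $I=\rad N$. If it is separable then $\rad M=MI$.
\end{theorem}

\begin{proof}
The ideal $I$ is the common annihilator of the modules $\Res W$ with $W$ simple.
Every simple $N$-module lies in one of them. They have length at most $d$, and
in the split case they are semisimple. This gives the statements on $\rad N$.

If $L\subset\Res W$ is simple then $\Ind\Res W$ lies in $\cW_L$, so it is a
quotient of some $n\Ind L$. Hence it is killed by $(\rad M)^d$, and by $\rad M$
in the separable case. The $N$-module $N/I$ embeds in a product of modules
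$\Res W$. The functor $\Ind$ is exact and preserves products. So $M/MI$ embeds
in a product of modules $\Ind\Res W$, and the statements on $\rad M$ follow.
\end{proof}

\begin{cor}
Let $H$ be a finite dimensional Hopf algebra over any field.
\begin{itemize}
\item[i)] If $H$ is cosemisimple then the Jacobson radical of every $H$-module
algebra is $H$-stable.
\item[ii)] If $H$ is semisimple and $N$ is semiprimitive then every faithfully
flat $H$-Galois extension of $N$ is semiprimitive. For a smash product $N\#H$ it
suffices that $\rad N$ contain no non-zero $H$-stable ideal.
\end{itemize}
\end{cor}

\begin{proof}
Use Theorem \ref{radical} and Example \ref{galois}. For $M=N\#H$ the ideal $I$
is $H$-stable, because $h\cdot n=h_{(1)}nS(h_{(2)})$.
\end{proof}

\subsection{Integrals and invariants}

A left integral of $H$ maps every $H$-module to its invariants. If $H$ is not
semisimple, however, the integral may act as zero, even on a domain. Clifford's
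theorem for bimodules provides a substitute for it.

\begin{theorem}\label{inv}
Let $H$ be a finite dimensional Hopf algebra and $\Lambda\neq0$ an $H$-module
algebra, not necessarily unital, without zero divisors. Then $\Lambda^H\ne0$. In
particular every non-zero $H$-stable one-sided ideal of an $H$-module domain
contains a non-zero invariant.
\end{theorem}

\begin{proof}
Let $J=x\Lambda[x]$ and $N=k\oplus J$, with $H$ acting trivially on the variable
$x$. Then $N$ is a unital domain and $J$ is an $H$-stable ideal. It suffices to
prove $J^H\ne0$. Put $M=N\#H$. It is free over $N$ on both sides, and $N$ is a
left $M$-module with submodule $J$.

We work with $N$-$N$ and with $M$-$N$ bimodules. In either category let $\cS$ be
the Serre subcategory of bimodules $Z$ with $ZI=0$ for some non-zero ideal $I$
of $N$. Call $Z'$ \emph{torsion-free} if it has no non-zero sub-bimodule in
$\cS$. A morphism $Z\to Z'$ modulo $\cS$ with torsion-free target is represented
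by a bimodule map $ZI\to Z'$, for some ideal $I\ne0$.

\smallskip\noindent\emph{Step 1: subquotients of $M$.}
The first symmetry of Example \ref{galois} acts on $N$-$N$ bimodules from the
left and preserves $\cS$. The bimodule $N$ is simple modulo $\cS$, and $PN=M$.
Let $Z$ be a subquotient of ${}_NM_N$. By Theorem \ref{main}, modulo $\cS$ it
has finite length and is both a quotient and a subobject of some $nM$. In
particular there are non-zero ideals $I_1,I_2$ and a map $f\colon ZI_1\to nM$
with $(\ker f)I_2=0$. Since $nM$ is free on both sides over the domain $N$, we
conclude:
\begin{equation}\label{torsion}
\begin{gathered}
\text{if $z\in Z$ is killed by a non-zero element of $N$ on the left,}\\
\text{or by a non-zero ideal on the right, then $zI_1I_2=0$.}
\end{gathered}
\end{equation}

For an ideal $I\ne0$ apply this to $Z=M/IM$. We find an ideal $I'\ne0$ with
$MI'\subset IM$. For $a\in I'$ this says $(h_{(1)}\cdot a)\#h_{(2)}\in I\ot H$,
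whence $H\cdot I'\subset I$. So every non-zero ideal of $N$ contains a non-zero
$H$-stable ideal. An $H$-stable ideal $I$ satisfies $IM=MI$. It follows that the
action from the right, by $-\ot_NM$, also preserves $\cS$, for both kinds of
bimodules.

\smallskip\noindent\emph{Step 2: a simple bimodule.}
Let $\ell\ne0$ be a left integral in $H$. In $M$ we have $ha\ell=(h\cdot a)\ell$
for $a\in N$. So $N\ell\cong N$ as an $M$-module, and $N\ell N$ is an $M$-$N$
bimodule. Modulo $\cS$ it is non-zero and has finite length. Let $T$ be a
quotient $M$-$N$ bimodule of $N\ell N$ which is simple modulo $\cS$.

By (\ref{torsion}) the elements of $T$ killed on the right by non-zero ideals
form a sub-bimodule in $\cS$. Factoring it out, we may assume that $T$ is
torsion-free. Then, by (\ref{torsion}) again, no non-zero element of $T$ is
killed on the left by a non-zero element of $N$.

Let $\bar\ell\ne0$ be the image of $\ell$ in $T$. Then $N\bar\ell\cong N$, and
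$T=\sum_{b\in N}N\bar\ell b$ is a sum of homomorphic images of $N$. So the
$M$-modules $T$ and $N$ have the same annihilator. Let $\Gamma$ be the quotient
of $M$ by this annihilator, regarded as an $M$-$N$ bimodule.

The bimodule $\Gamma$ is torsion-free. Indeed, let $\gamma I=0$ with $I\neq0$.
By (\ref{torsion}) for $T/IT$ there is an ideal $I'\ne0$ with $TI'\subset IT$.
Then $\gamma TI'=0$, so $\gamma T=0$ and $\gamma=0$.

\smallskip\noindent\emph{Step 3: comparing $\Gamma$ with $T$.}
By Step 1 there are a non-zero $H$-stable ideal $I$ and an $N$-$N$ bimodule map
$\pi\colon(nM)I\to T$ with cokernel in $\cS$. For $\gamma\in\Gamma I$ the map
$y\mapsto\gamma\pi(y)$ extends to a right $N$-linear map
$\theta(\gamma)\colon nM\to T$. For $\gamma=\gamma'a$ with $a\in I$ the
extension is $y\mapsto\gamma'\pi(ay)$, which makes sense since $IM=MI$. The
extension is unique since $T$ is torsion-free. We obtain an $M$-$N$ bimodule map
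\[ \theta\colon\Gamma I\longrightarrow\Hom_{-N}(nM,T)\cong n(T\ot_NM), \]
where the isomorphism comes from the Frobenius property. If $\theta(\gamma)=0$
then $\gamma$ kills the image of $\pi$. That image contains $TI'$ for some ideal
$I'\neq0$, so $\gamma=0$. Thus $\theta$ is injective.

Now apply Theorem \ref{main} to the simple object $T$, for the right action on
$M$-$N$ bimodules modulo $\cS$. By means of $\theta$, the non-zero object
$\Gamma$ contains a simple object $T'$ of the orbit of $T$. By b), $T$ embeds in
$T'\ot_NM\subset\Gamma\ot_NM$. The last bimodule is torsion-free, by adjunction
and Step 2. Since $T$ is torsion-free as well, we get an ideal $I''\ne0$ and an
injective $M$-$N$ bimodule map
\[ TI''\longrightarrow\Gamma\ot_NM . \]

\smallskip\noindent\emph{Step 4: the invariant.}
Choose $b\in I''$ with $\bar\ell b\ne0$. Then
$h\bar\ell b=\varepsilon(h)\bar\ell b$ for all $h\in H$. As a left $M$-module
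$\Gamma\ot_NM$ is a direct sum of copies of $\Gamma$. Hence there is
$0\ne\gamma\in\Gamma$ with $h\gamma=\varepsilon(h)\gamma$ for all $h$.

Since $\Gamma$ is torsion-free, $\gamma j\ne0$ for some $j\in J$. Since $\Gamma$
acts faithfully on $N$, we have $\gamma\cdot(ja)\ne0$ for some $a\in N$. This
element lies in $J$ and is invariant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} K.I. Beidar, P. Grzeszczuk, \emph{Actions of Lie algebras on rings
without nilpotent elements}, Algebra Colloq. {\bf 2} (1995) 105.

\bibitem{BT} K.I. Beidar, B. Torrecillas, \emph{On actions of Hopf algebras with
cocommutative coradical}, J. Pure Appl. Algebra {\bf 161} (2001) 13.

\bibitem{BCF} J. Bergen, M. Cohen, D. Fischman, \emph{Irreducible actions and
faithful actions of Hopf algebras}, Israel J. Math. {\bf 72} (1990) 5.

\bibitem{BSz} G. B\"ohm, K. Szlach\'anyi, \emph{Hopf algebroids with bijective
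antipodes: axioms, integrals and duals}, J. Algebra {\bf 274} (2004) 708.

\bibitem{Ch} A. Chirvasitu, \emph{Associative/Lie radical (co)invariance under
tracial (co)actions}, {\tt arXiv:2608.04851}.

\bibitem{Cl} A.H. Clifford, \emph{Representations induced in an invariant
subgroup}, Ann. of Math. {\bf 38} (1937) 533.

\bibitem{CSZ} K. Coulembier, M. Stroi\'nski, T. Zorman, \emph{Simple algebras
and exact module categories}, {\tt arXiv:2501.06629}.

\bibitem{Da} E.C. Dade, \emph{Clifford theory for group-graded rings}, J. Reine
Angew. Math. {\bf 369} (1986) 40.

\bibitem{EO} P. Etingof, V. Ostrik, \emph{Finite tensor categories}, Mosc. Math.
J. {\bf 4} (2004) 627.

\bibitem{FJ} E. Formanek, A.V. Jategaonkar, \emph{Subrings of Noetherian rings},
Proc. Amer. Math. Soc. {\bf 46} (1974) 181.

\bibitem{KSz} L. Kadison, K. Szlach\'anyi, \emph{Bialgebroid actions on depth
two extensions and duality}, Adv. Math. {\bf 179} (2003) 75.

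\bibitem{Kh} V.K. Kharchenko, \emph{Generalized identities with automorphisms},
Algebra and Logic {\bf 14} (1975) 132.

\bibitem{KMMZ} T. Kildetoft, M. Mackaay, V. Mazorchuk, J. Zimmermann,
\emph{Simple transitive 2-representations of small quotients of Soergel
bimodules}, Trans. Amer. Math. Soc. {\bf 371} (2019) 5551.

\bibitem{KT} H.F. Kreimer, M. Takeuchi, \emph{Hopf algebras and Galois
extensions of an algebra}, Indiana Univ. Math. J. {\bf 30} (1981) 675.

\bibitem{LMS} V. Linchenko, S. Montgomery, L.W. Small, \emph{Stable Jacobson
radicals and semiprime smash products}, Bull. London Math. Soc. {\bf 37} (2005)
860.

\bibitem{MMM} M. Mackaay, V. Mazorchuk, V. Miemietz, \emph{Applying projective
functors to arbitrary holonomic simple modules}, {\tt arXiv:2311.04191}.

\bibitem{MM} V. Mazorchuk, V. Miemietz, \emph{Cell 2-representations of finitary
2-categories}, Compos. Math. {\bf 147} (2011) 1519.

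\bibitem{Mo} S. Montgomery, \emph{Hopf Algebras and Their Actions on Rings},
CBMS Regional Conference Series in Mathematics {\bf 82}, AMS, 1993.

\bibitem{Sch} H.-J. Schneider, \emph{Representation theory of Hopf Galois
extensions}, Israel J. Math. {\bf 72} (1990) 196.

\bibitem{Sk} S. Skryabin, \emph{Projectivity and freeness over comodule
algebras}, Trans. Amer. Math. Soc. {\bf 359} (2007) 2597.

\bibitem{Sk2} S. Skryabin, \emph{Subrings of invariants for actions of finite
dimensional Hopf algebras}, {\tt arXiv:1903.06358}.

\bibitem{SvO} S. Skryabin, F. Van Oystaeyen, \emph{The Goldie theorem for
$H$-module algebras}, J. Algebra {\bf 305} (2006) 292.

\bibitem{St} J.T. Stafford, \emph{Non-holonomic modules over Weyl algebras and
enveloping algebras}, Invent. Math. {\bf 79} (1985) 619.

\bibitem{Ul} K.-H. Ulbrich, \emph{Galois extensions as functors of comodules},
Manuscripta Math. {\bf 59} (1987) 391.

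\end{thebibliography}
\end{document}
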